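\documentclass[leqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\def\s{\mathbb{S}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\tb}{tb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}{Example}[section]

\numberwithin{equation}{section}

\begin{document}

\title[Lagrangian self-shrinking annuli]{The classification of self-shrinking annuli \\ for the Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53E10, 53C42; Secondary 53D12}

\keywords{Mean curvature flow, self-shrinkers, Lagrangian surfaces,
Hopf differential, Clifford torus.}


\begin{abstract}
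We classify the properly immersed Lagrangian self-shrinking annuli and
M\"obius bands of bounded curvature in $\C^2$. We deduce that a singularity
of a flow of embedded Lagrangian tori, if modelled on a self-shrinker of
positive reach, is either a round cylinder or the extinction of the torus
at a point.
\end{abstract}

\maketitle

\section{Introduction}

An immersed surface $\phi:M\to\R^4\equiv\C^2$ is called a {\em self-shrinker}
when
\begin{equation}\label{shrinker}
H=-\phi^\bot ,
\end{equation}
where $H$ is the trace of the second fundamental form $\sigma$ and $\phi^\bot$
is the normal part of the position vector. The dilates $\sqrt{-2t}\,\phi$,
$t<0$, of such a surface move by mean curvature. By Huisken's monotonicity
formula \cite{Hu90}, the blow-ups of a type-1 singularity are self-shrinkers,
and those arising in this way are proper and have bounded $\sigma$. We study
the {\em Lagrangian} surfaces in this class. All surfaces are connected.

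In codimension one the simplest topological types are well understood. The
closed shrinking curves were found by Abresch and Langer \cite{AL86}, and
Brendle \cite{Br16} proved that {\em the plane, the round sphere and the round
cylinder are the only properly embedded self-shrinkers of genus zero in $\R^3$}.

For Lagrangian surfaces, as far as we know, topology alone has only settled the
simply connected case. There are no spheres (a theorem of Smoczyk, see
\cite[Theorem 2.1]{CL14} and \cite{CM18}), and the noncompact examples are
planes (cf.\ \cite{Ne07}). The other classification results assume a geometric
condition. Castro and Lerma classified the Hamiltonian stationary
self-shrinkers \cite{CL10} and characterized the Clifford torus
$\s^1\times\s^1$ by bounds on $|H|$ or $|\sigma|$ \cite{CL14}. Their conjecture
on the bound $|\sigma|^2\le2$ was proved by Li and Wang \cite{LiWa17}. Cheng,
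Hori and Wei \cite{CHW18} treated the case of constant $|\sigma|$, and J.~Lee
\cite{Le20} that of a reflection symmetry. Recently Lee and Yeon \cite{LY26}
showed that the Clifford torus has least area among compact orientable
Lagrangian self-shrinkers.

In this article we settle the next topological type, the annulus. The known
examples are the following.

\begin{example}\label{exAL}
If $\Gamma\subset\C$ is a closed Abresch-Langer curve, possibly multiply
covered, then $\Gamma\times\R\subset\C^2$ is a Lagrangian self-shrinker. We
call it an {\em Abresch-Langer cylinder}.
\end{example}

\begin{example}\label{exJLT}
Let $(w_1,w_2,e^{i\beta})$ be a periodic solution, with $\dot\beta>0$, of
\begin{equation}\label{ODE}
\dot w_1=-e^{i\beta}\,\overline{w}_2,\qquad
\dot w_2=e^{i\beta}\,\overline{w}_1,\qquad
\dot\beta=\im\,(e^{-i\beta}w_1w_2).
\end{equation}
Then
\begin{equation}\label{JLT}
\phi(t,s)=\bigl(w_1(t)\cosh s,\ w_2(t)\sinh s\bigr)
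\end{equation}
is a Lagrangian self-shrinking annulus with two conical ends. These surfaces
were found by Joyce, Lee and Tsui \cite{JLT10}, and we call them
{\em Joyce-Lee-Tsui annuli}.
\end{example}

\begin{example}\label{exLW}
One of the Joyce-Lee-Tsui annuli,
\[
(t,s)\mapsto\Bigl(\tfrac{1}{\sqrt2}\,e^{2it}\cosh s,\ e^{-it}\sinh s\Bigr),
\]
covers twice an embedded M\"obius band. This is the {\em Lee-Wang M\"obius
band} \cite{LW09}, whose stability is studied in \cite{BLZ26}.
\end{example}

Our main result says that there are no others. It assumes no symmetry, no
pinching and no embeddedness.

\begin{theorem}\label{main}
Let $\phi:M\to\C^2$ be a noncompact, properly immersed Lagrangian
self-shrinker with bounded second fundamental form. Suppose that
$\chi(M)\ge0$, that is, $M$ is a disc, an annulus or a M\"obius band. Then, up
to a unitary transformation and after passing to the orientable double cover if
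$M$ is a M\"obius band, $\phi$ is a plane, an Abresch-Langer cylinder or a
Joyce-Lee-Tsui annulus.
\end{theorem}

In the embedded case we obtain a Lagrangian counterpart of Brendle's theorem
for these topological types.

\begin{corollary}\label{embedded}
If in addition $\phi$ is an embedding, then $M$ is a plane, the round cylinder
$\s^1\times\R$ or the Lee-Wang M\"obius band.
\end{corollary}

Annuli are exactly what is needed to understand the flow of Lagrangian tori.
One motivation of \cite{CL14} was Question 7.4 of Neves \cite{Ne11}, which asks
for a condition under which a Lagrangian torus becomes extinct and, after
rescaling, converges to the Clifford torus. Being Hamiltonian isotopic to the
Clifford torus is not enough \cite{Ne10}, even for arbitrarily small
deformations \cite{ELS20}.

Let $L_t$, $0\le t<T$, be a mean curvature flow of embedded Lagrangian tori in
$\C^2$. We say that it has a singularity at $(x_0,T)$ {\em modelled on} a
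connected nonplanar self-shrinker $N$ if, for some sequence $t_k\to T$, the
tori $(L_{t_k}-x_0)/\sqrt{2(T-t_k)}$ converge to $N$ smoothly on compact sets
and with multiplicity one. We say that $N$ has {\em positive reach} if it is
properly embedded and has an embedded tubular neighbourhood of constant radius.
Compact embedded self-shrinkers and the round cylinder have this property. So
does every embedded self-shrinker that is smoothly asymptotic, with
multiplicity one, to a cone with embedded link.

\begin{theorem}\label{flow}
Suppose that a mean curvature flow $L_t$ of embedded Lagrangian tori in $\C^2$
has a singularity at $(x_0,T)$ modelled on a self-shrinker $N$ of positive
reach. Then:
\begin{enumerate}
\item either $N$ is the round cylinder $\s^1\times\R$, up to a unitary
transformation,
\item or $N$ is a torus and $L_t$ shrinks to the point $x_0$ as $t\to T$.
\end{enumerate}
\end{theorem}

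In particular, such flows never form conical singularities with embedded link.
In two important cases the initial torus decides which alternative occurs.
Recall that a Lagrangian torus is {\em monotone} if its Liouville class is a
positive multiple of its Maslov class.

\begin{theorem}\label{clifford}
In the situation of Theorem \ref{flow}, if $L_0$ is not monotone, then $N$ is
the round cylinder. If $L_0$ is Hamiltonian isotopic to a Clifford torus
$\s^1(r)\times\s^1(r)$, then $T=r^2/2$, $N$ is a torus and $L_t$ shrinks to a
point.
\end{theorem}

To prove Theorem \ref{main} we study the level curves of the Lagrangian angle.
We use the rotating complex structure that Lee and Yeon \cite{LY26} attach to
these curves. The curvature of the level curves defines a complex function $P$,
whose imaginary part vanishes on the examples and plays the role of Shiffman's
function for minimal annuli \cite{Sh56}. We subtract from $P$ the value it
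would have on a Joyce-Lee-Tsui surface with a prescribed first integral. This
gives a one-parameter family of Hopf differentials, in the spirit of G\'alvez
and Mira \cite{GM20}. Their zeros have positive index, while their winding
numbers at infinity have the opposite sign.

The argument needs the ends and does not apply to compact surfaces. Thus
Theorem \ref{clifford} only addresses the extinction part of Neves' question,
and it does so under a hypothesis on the singularity. We do not prove that the
Clifford torus is the only embedded Lagrangian self-shrinking torus
(\cite[Question 1.1]{Le20}; the analogue in $\C P^2$ was proved in
\cite{LMY26}). As for the noncompact case, we conjecture that {\em Theorem
\ref{main} holds without the bound on the second fundamental form}.

\section{Preliminaries}

Let $\phi:M\to\C^2$ be an oriented Lagrangian immersion and let $J$ denote
multiplication by $i$. The Lagrangian angle $\beta$ is defined by
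$\phi^*(dz_1\wedge dz_2)=e^{i\beta}d\mu$, and $H=J\nabla\beta$. Hence
(\ref{shrinker}) is equivalent to
\begin{equation}\label{dbeta}
d\beta=\langle J\phi,d\phi\rangle .
\end{equation}
From now on $\phi$ is a self-shrinker and $f=|\phi|^2/2$. Then
\begin{equation}\label{lap}
\triangle f=2-|H|^2,\qquad \triangle\beta=\langle\nabla f,\nabla\beta\rangle .
\end{equation}
At each point of $M$ consider the map
\[
R(z_1,z_2)=e^{i\beta}(-\overline z_2,\overline z_1).
\]
It is an orthogonal complex structure of $\R^4$ with $RJ=-JR$ and
$dR=JR\,d\beta$, and it rotates the tangent plane by $\pi/2$. For $v\neq0$, the
vectors $v,Jv,Rv,JRv$ form an orthogonal basis and have the same length. By
(\ref{lap}), the 1-form
\begin{equation}\label{eta}
\eta=-e^{-f}\langle R\nabla\beta,\cdot\,\rangle
\end{equation}
is closed.

\vspace{0.2cm}

On the open set where $H\ne0$ (and therefore $\phi\neq0$) we put
\[
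X=\frac{\nabla\beta}{|\nabla\beta|^2},\qquad Y=-RX,\qquad
\nu=\frac1{|H|^2},\qquad m=Xf,\qquad p=Yf .
\]
Thus $X\beta=1$, $Y\beta=0$, $X\phi=R\,Y\phi$ and $|X|^2=|Y|^2=\nu$. Evaluating
the closed forms $d\beta$ and $\eta$ on $X$ and $Y$, we find
\[
[X,Y]=-mY .
\]
By (\ref{dbeta}), $\langle Y\phi,J\phi\rangle=0$ and
$\langle Y\phi,JR\phi\rangle=\langle X\phi,J\phi\rangle=1$. Also
$\langle Y\phi,R\phi\rangle=-m$. Therefore
\begin{equation}\label{first}
\begin{gathered}
2f\,Y\phi=p\phi-mR\phi+JR\phi,\qquad 2f\,X\phi=m\phi+pR\phi+J\phi,\\
2f\nu=1+m^2+p^2 .
\end{gathered}
\end{equation}
Differentiating $\langle Y\phi,J\phi\rangle=0$ and
$\langle Y\phi,JR\phi\rangle=1$ along $Y$, we see that $YY\phi$ is orthogonal
to $J\phi$ and $JR\phi$. So there are real functions $a,b$ such that
\begin{equation}\label{second}
\begin{gathered}
YY\phi=a\phi-bR\phi,\qquad XY\phi=b\phi+aR\phi-mY\phi,\\
XX\phi=JX\phi-a\phi+bR\phi-mX\phi .
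\end{gathered}
\end{equation}
Here the last two formulas follow from the first, from $X\phi=R\,Y\phi$ and
from the commutator. Taking inner products we obtain
\begin{gather}
Yp=\nu+2fa,\qquad Ym=2fb,\qquad Xm=\nu-1-m^2-2fa,\label{mp}\\
X\nu=2(bp-am-m\nu),\qquad Y\nu=2(ap+bm).\label{nu}
\end{gather}
Next we expand the identity $X(YY\phi)=Y(XY\phi)-m\,YY\phi$. After cancelling
$aX\phi+bY\phi$ from both sides, it reads
\[
(Xa)\phi-(Xb)R\phi-bJR\phi=(Yb)\phi+(Ya)R\phi-2fb\,Y\phi-2m(a\phi-bR\phi).
\]
By (\ref{first}), this means that
\begin{equation}\label{codazzi}
Xa=Yb-pb-2ma,\qquad Xb=-Ya-3mb .
\end{equation}
With $P=a+ib$ and $D=X+iY$, equations (\ref{nu}) and (\ref{codazzi}) become
\begin{equation}\label{complex}
D\nu=-2m\nu-2(m-ip)\overline P,\qquad DP=-2mP-(p+im)\im P .
\end{equation}

Indices of zeros will be computed with the orientation for which $(X,Y)$ is
positive. For this orientation $D$ is a nonzero multiple of
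$\partial/\partial\overline z$ in any conformal chart. The key to Theorem
\ref{main} is the function
\[
U(f,\nu,A)=\frac{\nu}{A}-2f-2\log|A|,\qquad
\frac{\partial U}{\partial A}=-\frac{\nu+2A}{A^2}.
\]

\begin{lemma}\label{hopf}
Let $A$ be a smooth real function on a connected open subset of $\{H\ne0\}$.
Suppose that either $A\equiv0$, or $A(\nu+2A)$ never vanishes and $U(f,\nu,A)$
is constant. Then $W=P-A$ either vanishes identically or has only isolated
zeros, all of positive index.
\end{lemma}

\begin{proof}
In the second case we apply $D$ to $U(f,\nu,A)$. Using $Df=m+ip$,
(\ref{complex}) and $\overline P=A+\overline W$, we get
\[
\frac{\nu+2A}{A^2}\,DA=\frac{D\nu}{A}-2(m+ip)
=-\frac{2m(\nu+2A)}{A}-\frac{2(m-ip)}{A}\,\overline W .
\]
Since $\im P=\im W$, it follows that
\[
DW=-2mW-(p+im)\im W+\frac{2A(m-ip)}{\nu+2A}\,\overline W .
\]
This also holds if $A\equiv0$. Hence $|\partial_{\overline z}W|\le C|W|$
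locally. By the similarity principle \cite{Ve62}, $W$ is locally the product of
a holomorphic function and a continuous function without zeros.
\end{proof}

\vspace{0.2cm}

Assume now that $\phi$ is proper and that $\sigma$ is bounded, and let
$C_0=\sup|H|$. Since $|\nabla f|^2=|\phi|^2-|H|^2$, we have
$|\nabla f|\ge|\phi|/2$ on $\{|\phi|\ge r_0\}$ for any $r_0>2C_0$. So this set
consists of finitely many annuli, the {\em ends} of $M$, and each end is
foliated by the circles $|\phi|=r$. Proper self-shrinkers have Euclidean area
growth \cite{DX13}. Integrating $\triangle f\le2$, we conclude that these
circles have length $O(r)$.

The following dichotomy is a simple analogue, for bounded curvature, of
L.~Wang's theorem on the ends of self-shrinkers in $\R^3$ \cite{Wa16}.

\begin{lemma}\label{ends}
Each end $E$ of $M$ is of one of the following types.
\begin{enumerate}
\item {\em Conical.} After shrinking $E$, we can add a circle at infinity to
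obtain a compact annulus $\overline E=\s^1\times[0,y_0]$, with second
coordinate $y=|\phi|^{-2}$, on which $\xi=\phi/|\phi|$ and $e^{i\beta}$ are
smooth. The {\em link} $\xi(\cdot,0)$ is an immersed Legendrian curve in
$\s^3$. If $d\beta$ vanishes to infinite order at a point of $\{y=0\}$, then
$\beta$ is constant on $\{y=0\}$.
\item {\em Cylindrical.} Every divergent sequence of base points in $E$ has a
subsequence along which suitable translates of $\phi$ converge smoothly, as
pointed immersions, to a unitary image of an Abresch-Langer cylinder.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_t$, $-1/2\le t<0$, be the flow of $\nabla f/(-2t)$ with
$\psi_{-1/2}={\rm id}$. Then $F(z,t)=\sqrt{-2t}\,\phi(\psi_t(z))$ is a mean
curvature flow and $|\partial_tF|\le C_0/\sqrt{-2t}$. Hence $F(z,t)$ converges
uniformly to a limit $x_z$ as $t\to0$, and
\begin{equation}\label{speed}
|F(z,t)-x_z|\le C_0\sqrt{-2t},\qquad |F(z,t)-\phi(z)|\le C_0 .
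\end{equation}
Let $E'$ be the set of $z\in E$ with $|\phi(z)|>r_0+C_0$. For these points
$x_z\ne0$.

Fix $z\in E'$ and $t_k\to0$, and put $\rho_k=\sqrt{-2t_k}$. Up to
reparametrization, the parabolic rescalings of $F$ at $(x_z,0)$ are the
translates $\phi_k=\phi-x_z/\rho_k$, with base points $\psi_{t_k}(z)$. By
(\ref{speed}), the curvature bound and the interior estimates, a subsequence
converges smoothly to a complete Lagrangian immersion $N$. By the monotonicity
formula \cite{Hu90}, $N$ is a self-shrinker with bounded area ratios. Since
$x_z^\bot=\rho_k(\phi^\bot-\phi_k^\bot)\to0$, the vector $x_z$ is everywhere
tangent to $N$. So $N=\Gamma\times\R x_z$, where $\Gamma$ is a complete
shrinking curve in $(\C x_z)^\bot$ with bounded length ratios. Such a curve is
a line or a closed Abresch-Langer curve \cite{AL86}.

Suppose that for some $z\in E'$ no limit is a plane. The functions
$|\phi|-|x_z|/\rho_k$ converge to the height function of $N$ in the direction
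$x_z$. Hence the circle $|\phi|={\rm const}$ through $\psi_{t_k}(z)$ converges
to a cross-section of $N$ and has bounded length. Every distant point of $E$
lies on the circle through some $\psi_t(z)$. So $E$ is cylindrical.

Suppose instead that for every $z\in E'$ some limit is a plane. Fix $z$ and a
large number $\Lambda$. For $k$ large, the intrinsic disc of radius
$4\Lambda\rho_k$ about $z$ at time $t_k$ is, after scaling, as close as we like
to a flat disc. By (\ref{speed}), the restriction of $F$ to this disc is proper
in the ball $B(x_z,2\Lambda\rho_k)$ for $t_k\le t<0$. By the localized
monotonicity formula \cite{Ec04}, its Gaussian density ratios near $(x_z,0)$
are arbitrarily close to or below one. White's local regularity theorem
\cite{Wh05} then bounds the curvature near $z$ up to time $0$. Consequently $F$
extends to a smooth family of immersions on $E'\times[-1/2,0]$.

Fix $r>r_0+2C_0$ and let
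$\overline E=\{(z,t)\in E'\times[-1/2,0]:|F(z,t)|=r\}$. This set is compact by
(\ref{speed}). As $|F^\bot|\le C_0\sqrt{-2t}<r$, it is a smooth surface fibred
by the circles $t={\rm const}$. The map $(z,t)\mapsto\psi_t(z)$ identifies
$\overline E\cap\{t<0\}$ with $E\cap\{|\phi|\ge r\}$, and then $y=-2t/r^2$ and
$\xi=F/r$. At $t=0$ we have $F^\bot=0$, so $F(\cdot,0)$ is a piece of a
Lagrangian cone and the link is Legendrian.

Finally, the Lagrangian angle of $F$ solves $\partial_t\beta=\triangle\beta$.
It is constant along the scaling field $F^\top+2t\partial_t$, which is
transverse to $\overline E$. So if $d\beta$ vanishes to infinite order at a
point of $\{y=0\}$, it does so in space-time. A solution of a linear parabolic
equation with smooth coefficients that vanishes to infinite order at a point
vanishes near that point in the same time slice \cite{EF03}. (To apply this in
an open set, continue the coefficients, and then the solution, slightly past
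$t=0$.) Thus $\beta(\cdot,0)$ is locally constant, and by the equation $d\beta$
vanishes to infinite order at the nearby points. The set of such points is
therefore open and closed in the circle $\{y=0\}$.
\end{proof}

\section{Self-shrinking annuli in Euclidean 4-space}

We now describe the families in Theorem \ref{main} and find their embedded
members.

\subsection{Abresch-Langer cylinders}

A closed shrinking curve $\Gamma$ has nowhere vanishing curvature $k$, and the
only simple one is the unit circle \cite{AL86}. On $\Gamma\times\R$ the angle
$\beta$ is the tangent angle of $\Gamma$. So $|H|=|k|>0$, the period of
$d\beta$ along $\Gamma$ is not zero, and the level curves of $\beta$ are the
rulings. Along each ruling $Y\phi$ is constant, and therefore $P\equiv0$.

\subsection{Joyce-Lee-Tsui annuli}

System (\ref{ODE}) is the case $n=2$, $\lambda_1=-\lambda_2=C=1$, $\alpha=-1$
of \cite[Theorem A]{JLT10}, with the parameter reversed. Its periodic solutions
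are dense \cite[Theorem F]{JLT10}. The map (\ref{JLT}) satisfies
$\phi_t=R\phi_s$ and (\ref{dbeta}). It is proper and $|\sigma|=O(1/\cosh s)$.

Put $Z=e^{-i\beta}w_1w_2$ and $x=|w_1|^2$. From (\ref{ODE}),
\begin{equation}\label{Z}
\dot x=-2\re Z,\qquad \dot Z=-iZ\im Z+|w_1|^2-|w_2|^2 ,
\end{equation}
and there are positive constants $\rho,\gamma$ such that
$|w_1|^2+|w_2|^2=\rho$ and $\im Z=\gamma e^{x/2}$. Hence
\begin{equation}\label{xdot}
\begin{gathered}
\dot x^2=4\bigl(x(\rho-x)-\gamma^2e^x\bigr),\\
\frac{d}{dt}\arg w_1=\frac{\im Z}{|w_1|^2},\qquad
\frac{d}{dt}\arg w_2=-\frac{\im Z}{|w_2|^2}.
\end{gathered}
\end{equation}
Moreover $\ddot w_1=i\dot\beta\dot w_1-w_1$, so the plane curve $w_1$ has
curvature
\begin{equation}\label{curv}
\gamma\,e^{x/2}\,\frac{1+\rho-x}{(\rho-x)^{3/2}},
\end{equation}
which is a strictly increasing function of $x$.

\subsection{Lee-Wang annuli}

If $x$ is constant, (\ref{Z}) gives $\re Z=0$ and
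\begin{equation}\label{LWrel}
\frac1{|w_1|^2}-\frac1{|w_2|^2}=1 .
\end{equation}
Up to unitary transformations and a change of $t$, the periodic solutions of
this kind give the Hamiltonian stationary annuli of Lee and Wang \cite{LW09},
\[
\Psi_{k,l}(t,s)=\sqrt{k-l}\,\Bigl(\frac{e^{ikt}}{\sqrt k}\cosh s,\
\frac{e^{-ilt}}{\sqrt l}\sinh s\Bigr),
\]
where $k>l\ge1$ are coprime. Example \ref{exLW} is $\Psi_{2,1}$. Its only
identification is $(t,s)\sim(t+\pi,-s)$, so its image is an embedded M\"obius
band.

\begin{proposition}\label{mobius}
If a Joyce-Lee-Tsui annulus covers an embedded surface $N$, then $N$ is the
Lee-Wang M\"obius band, up to a unitary transformation.
\end{proposition}

\begin{proof}
The fixed set of the involution $(z_1,z_2)\mapsto(z_1,-z_2)$ of $N$ is the
trace of $w_1$. So this trace is a simple closed curve. Since $\arg w_1$ is
strictly increasing, the curve is traversed once in a time $t_0$ during which
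$\arg w_1$ increases by $2\pi$.

Suppose that $x$ is not constant. Put $g(x)=(\rho-x)e^{-x}/\gamma^2$. As
$xg(x)$ is log-concave, (\ref{xdot}) shows that $x$ oscillates monotonically
between the two roots $x_-<x_+$ of $xg(x)=1$. The function $g$ is strictly
convex on $(0,\rho)$, so $g(x)<(x_++x_--x)/(x_+x_-)$ between the roots. During
one full oscillation $\arg w_1$ therefore increases by
\[
\int_{x_-}^{x_+}\frac{dx}{x\sqrt{xg(x)-1}}>
\int_{x_-}^{x_+}\frac{\sqrt{x_+x_-}\;dx}{x\sqrt{(x-x_-)(x_+-x)}}=\pi .
\]
Hence there is exactly one oscillation in time $t_0$. By (\ref{curv}), the
curvature of the simple closed curve $w_1$ has only two local extrema. This
contradicts the four vertex theorem.

So $x$ is constant, and $|w_2|>|w_1|$ by (\ref{LWrel}). In time $t_0$ the
argument of $w_2$ decreases by $2\pi|w_1|^2/|w_2|^2\in(0,2\pi)$. The tangent
planes at $(0,0)$ and $(t_0,0)$ coincide, so $w_2(t_0)=\pm w_2(0)$. Thus
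$|w_2|^2=2|w_1|^2$, and (\ref{LWrel}) gives $|w_1|^2=1/2$, $|w_2|^2=1$.
\end{proof}

\section{Proof of the results}

{\em Proof of Theorem \ref{main}.}

Passing to the double cover if necessary, we assume that $M$ is an oriented
disc or annulus. If $H\equiv0$, then $\phi^\bot\equiv0$, so $M$ is a smooth
minimal cone, that is, a plane. We assume that $H\not\equiv0$.

\vspace{0.2cm}

{\em Step 1. Global coordinates.}
The closed form (\ref{eta}) satisfies $|\eta|\le C_0e^{-f}$, and the circles
$|\phi|=r$ have length $O(r)$. Letting $r\to\infty$, we see that $\eta$ has no
periods, so $\eta=d\tau$. Integrating $\eta$ along these circles and along the
gradient lines of $f$, we see that $\tau$ has a finite limit at each end.

The function $\tau$ is not constant and solves ${\rm div}(e^f\nabla\tau)=0$. By
the maximum principle $M$ cannot be a disc. So $M$ is an annulus, the two
limits $\tau_-<\tau_+$ are distinct, and $\tau:M\to(\tau_-,\tau_+)$ is proper.
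Again by the maximum principle, no component of a regular level set bounds a
disc and no two of them bound an annulus. So each regular level set is one
essential circle. The critical points of $\tau$ are isolated and have negative
index \cite{HW53}. By the Poincar\'e-Hopf theorem there are none between two
regular levels, and hence none at all.

Thus $H$ never vanishes and $\beta$ is strictly monotone on the level circles
of $\tau$. We orient all essential circles so that $\Theta=\oint d\beta>0$. Then
\begin{equation}\label{coord}
(\beta,\tau):M\to(\R/\Theta\Z)\times(\tau_-,\tau_+)
\end{equation}
is a diffeomorphism, $X=\partial_\beta$ and $Y=e^{-f}\partial_\tau$. In
particular each level set of $\beta$ is a single line joining the two ends.

Let $E_\pm$ be the end where $\tau\to\tau_\pm$. Reversing the orientation of
$M$ replaces $(\beta,\tau,Y,P)$ by $(\beta+\pi,-\tau,-Y,\overline P)$, so it
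suffices to analyse $E_+$.

\vspace{0.2cm}

{\em Step 2. If $E_+$ is cylindrical, there are constants $c,C>0$ such that}
\begin{equation}\label{cyl}
c\le\nu\le C\ \text{ on }E_+,\qquad fP\to0\ \text{ at infinity}.
\end{equation}
Indeed, (\ref{lap}) gives $m=\triangle\beta/|\nabla\beta|^2$, and (\ref{mp})
gives
\[
2fP=\nu-1-m^2-Xm+iYm .
\]
So $\nu$ and $2fP$ are local expressions in $\beta$ and the induced metric, and
these are unchanged by translations. Along the sequences of Lemma \ref{ends}
they converge to the same expressions for an Abresch-Langer cylinder, where
$H\ne0$ and $P=0$. This proves (\ref{cyl}).

\vspace{0.2cm}

{\em Step 3. Expansions at a conical end.}
Suppose that $E_+$ is conical. We use coordinates $(\vartheta,y)$ on
$\overline E_+$, where $\vartheta$ is arclength on the link, and write $O(y^k)$
for $y^k$ times a smooth function on $\overline E_+$.

We first show that $\beta_\vartheta\neq0$ on $\{y=0\}$. The induced metric is
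$dy^2/(4y^3)+|d\xi|^2/y$. Its inverse has components
\[
g^{\vartheta\vartheta}=y+O(y^2),\qquad g^{\vartheta y}=O(y^3),\qquad
g^{yy}=4y^3+O(y^4).
\]
Since $f=1/(2y)$, equation (\ref{lap}) takes the form
\[
2\beta_y+\beta_{\vartheta\vartheta}=O(1)\beta_\vartheta+O(y)\beta_y
+O(y)\beta_{\vartheta\vartheta}+O(y^2)\beta_{\vartheta y}+O(y^2)\beta_{yy}.
\]
Suppose that $\beta_\vartheta(0,0)=0$. As $\Theta>0$, Lemma \ref{ends} shows
that the Taylor series of $\beta-\beta(0,0)$ is not zero. Give $\vartheta$
weight $1$ and $y$ weight $2$, and let $h$ be the homogeneous part of lowest
weight $d$. Then $d\ge2$ and $2h_y+h_{\vartheta\vartheta}=0$. So $h$ is a
nonzero multiple of $y^{d/2}{\rm He}_d(\vartheta/\sqrt y)$, where the Hermite
polynomial ${\rm He}_d$ has $d$ simple real zeros. We apply the implicit
function theorem to $y^{-d/2}(\beta-\beta(0,0))$ in the variables
$(\vartheta/\sqrt y,\sqrt y)$. It shows that one level set of $\beta$ contains
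$d\ge2$ disjoint arcs going to infinity in $E_+$. This contradicts
(\ref{coord}).

Hence we can use $(\beta,y)$ as coordinates near $\{y=0\}$. There $p$ does not
vanish, and so $p>0$. With $\kappa=yp$ we have, for $y>0$,
\[
Y=-2\kappa y\,\partial_y,\qquad X=\partial_\beta-2y^2m\,\partial_y .
\]
From (\ref{first}), $Y\xi=y(JR-mR)\xi$ and $X\xi=(\kappa R+yJ)\xi$. Therefore
\[
\partial_y\xi=\frac{mR\xi-JR\xi}{2\kappa},\qquad
\langle\partial_\beta\xi,R\xi\rangle
=\kappa\Bigl(1+y^2\frac{m^2}{\kappa^2}\Bigr).
\]
The first formula shows that $1/\kappa$ and $m/\kappa$ are smooth up to $y=0$,
and then the second shows that $\kappa$ is. So $\kappa$ and $m$ are smooth and
$\kappa>0$ up to $y=0$. Now (\ref{first}) and (\ref{mp}) give
\begin{equation}\label{cone}
\begin{gathered}
\nu=\frac{\kappa^2}{y}+y(1+m^2),\qquad
\nu-2fa=2\kappa\kappa_y+2y(1+m^2),\\
a=\kappa^2+O(y),\qquad b=y^2b_0,\quad\text{where }b_0=-2\kappa m_y .
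\end{gathered}
\end{equation}
In particular $a>0$ near infinity, and the function
\[
u=U(f,\nu,a)=\frac{\nu-2fa}{a}-2\log a
\]
is smooth up to $y=0$. By (\ref{nu}) and (\ref{codazzi}),
\[
Xu=\frac{(\nu+4a)\,pb-(\nu+2a)\,Yb}{a^2}.
\]
Letting $y\to0$ and using (\ref{cone}), we obtain
\begin{equation}\label{boundary}
\partial_\beta u=b_0/\kappa\qquad\text{on }\{y=0\}.
\end{equation}

\vspace{0.2cm}

{\em Step 4. If $b\not\equiv0$, then $P$ takes no value in $[0,\infty)$.}
On $(0,\infty)$ the function $A\mapsto U(f,\nu,A)$ decreases from $+\infty$ to
$-\infty$. So for each $\lambda\in\R$ there is a unique positive function
$A_\lambda$ on $M$ with $U(f,\nu,A_\lambda)=\lambda$, and it depends smoothly
on the point and on $\lambda$. Put $W_\lambda=P-A_\lambda$. Since
$\im W_\lambda=b\not\equiv0$, Lemma \ref{hopf} shows that all zeros of
$W_\lambda$ are isolated and have positive index.

Suppose that $P$ is real and positive at some point. Then some $W_{\lambda_0}$
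vanishes there. As the index is not zero, $W_\lambda$ has a zero for every
$\lambda$ near $\lambda_0$. By Sard's theorem we can choose such a $\lambda$
that is a regular value of $u|_{\{y=0\}}$ at each conical end. We claim that
$W_\lambda$ has no zeros on the distant circles $c_+=E_+\cap\{|\phi|=r\}$ and
that
\begin{equation}\label{winding}
\wind(W_\lambda,c_+)\ge0 .
\end{equation}

If $E_+$ is cylindrical, then $\nu\le C$ forces $A_\lambda<1$ for large $f$,
and hence $A_\lambda>\nu/(2f+\lambda)$. By (\ref{cyl}), $\re W_\lambda<0$ near
infinity, and the winding number is zero.

If $E_+$ is conical, then $\re W_\lambda=a-A_\lambda$ has the sign of
$\lambda-u$. For small $y$, the zeros of $\lambda-u$ on the circle
$y={\rm const}$ are simple. At each of them $\im W_\lambda=b$ is nonzero and has
the sign of $\partial_\beta u$, by (\ref{boundary}). So, as $\beta$ increases,
$W_\lambda$ crosses the imaginary axis only from right to left above the
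origin and from left to right below it. All crossings are counterclockwise, and
(\ref{winding}) follows.

Reversing the orientation conjugates $W_\lambda$, so
$\wind(W_\lambda,c_-)\le0$ for the distant circles $c_-$ in $E_-$. The sum of
the indices of the zeros between the two circles is
\[
\wind(W_\lambda,c_-)-\wind(W_\lambda,c_+)\le0,
\]
which is a contradiction. So $P$ takes no positive value. It has no zeros
either, because near a zero of positive index it would take all small values.

\vspace{0.2cm}

{\em Step 5. We have $b\equiv0$.}
Suppose not. By (\ref{mp}),
\begin{equation}\label{mixed}
2fb=e^{-f}\,\partial_\tau\partial_\beta f .
\end{equation}
The integral of $\partial_\beta\partial_\tau f$ over a circle
$\tau={\rm const}$ is zero, so $b$ vanishes somewhere on each of these circles.
By Step 4 there is a divergent sequence $z_k\in E_+$ with $b(z_k)=0$ and
$a(z_k)<0$. By (\ref{cone}), $E_+$ is not conical, so (\ref{cyl}) holds.

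Fix a large $f_0$ such that $f|P|\le\nu/10$ on $E_+\cap\{f\ge f_0\}$, and let
$\lambda_k$ be the value of $U(f,\nu,a)$ at $z_k$. Since $\nu/|a|\ge10f$ there
and $a(z_k)\to0$, we have $\lambda_k\le-10f(z_k)$ for large $k$. So $z_k$ is an
interior point of the annulus
\[
\Omega_k=E_+\cap\{f_0\le f\le-\lambda_k/4\}.
\]
On $(-\nu/2,0)$ the function $A\mapsto\nu/A-2\log|A|$ decreases from
$-2-2\log(\nu/2)$ to $-\infty$, and $\lambda_k+2f\le\lambda_k/2$ on $\Omega_k$.
Hence, for large $k$, the equation $U(f,\nu,A)=\lambda_k$ has a unique solution
$A^k\in(-\nu/2,0)$ on $\Omega_k$. It is smooth, and
\[
A^k=(1+o(1))\,\frac{\nu}{\lambda_k+2f}
\]
uniformly on $\Omega_k$ as $k\to\infty$. The function $W^k=P-A^k$ vanishes at
$z_k$.

On the circle $f=f_0$ we have $A^k\to0$. So for large $k$ the function $W^k$
has no zeros there and has the same winding number as $P$, which is zero by
Step 4. On the circle $f=-\lambda_k/4$ we have
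$-A^k=(1+o(1))\nu/(2f)>|P|$. So $\re W^k>0$ there, and the winding number is
zero again. By Lemma \ref{hopf}, $W^k$ has no zeros in $\Omega_k$. This
contradiction proves that $b\equiv0$.

\vspace{0.2cm}

{\em Step 6. Integration.}
Now (\ref{codazzi}) says that $Ya=0$ and $Xa=-2ma$. So $a$ depends only on
$\beta$, and it is either identically zero or nowhere zero. Along the level
curves of $\beta$ we have $YY\phi=a\phi$. If $a<0$, these curves are bounded in
$\C^2$, which is impossible because $\phi$ is proper.

If $a\equiv0$, then (\ref{second}) shows that $v=Y\phi/|Y\phi|$ is a constant
vector. It is tangent to $M$, and $\langle\phi,Jv\rangle=0$ by (\ref{dbeta}).
So $M=\Gamma\times\R v$ with $\Gamma\subset(\C v)^\bot$ a closed shrinking
curve, and $\phi$ is an Abresch-Langer cylinder.

Finally let $a>0$. The fields $\partial_t=X/\sqrt a$ and
$\partial_s=Y/\sqrt a$ commute, because $[X,Y]=-mY$ and $Xa=-2ma$. Both are
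complete: the orbits of $\partial_t$ are circles, and $\phi_{ss}=\phi$ with
$\phi$ proper. By (\ref{mixed}), $f=f_1(\beta)+f_2(\tau)$. We take $s=0$ on a
circle $\tau=\tau_0$ where $f_2$ attains its minimum. Then
\[
\phi(t,s)=V_1(t)\cosh s+V_2(t)\sinh s
\]
with $V_1,V_2$ periodic and nowhere zero. At $s=0$ we have
$\langle V_1,V_2\rangle=f_s=0$ and $\langle JV_1,V_2\rangle=\beta_s=0$. So
$V_1$ and $V_2$ are orthogonal for the Hermitian product.

The equation $\phi_t=R\phi_s$ gives $\dot V_1=RV_2$ and $\dot V_2=RV_1$. Since
$RV_2$ is Hermitian orthogonal to $V_2$, it lies in $\C V_1$. Therefore the
complex lines $\C V_1$ and $\C V_2$ do not depend on $t$. After a
transformation in $SU(2)$, which commutes with $R$, we have $V_1=(w_1,0)$ and
$V_2=(0,w_2)$. The equations for $\dot V_1,\dot V_2$ are now the first two in
(\ref{ODE}). The third is (\ref{dbeta}) at $s=0$, and
$\dot\beta=1/\sqrt a>0$. So $\phi$ is a Joyce-Lee-Tsui annulus. \qed

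\vspace{0.3cm}

{\em Proof of Corollary \ref{embedded}.}

If an Abresch-Langer cylinder covers an embedded surface, then $\Gamma$ covers
a simple curve, which is the unit circle. The remaining case is Proposition
\ref{mobius}. \qed

\vspace{0.3cm}

{\em Proof of Theorem \ref{flow}.}

Put $\widetilde L_k=(L_{t_k}-x_0)/\sqrt{2(T-t_k)}$. If $N$ is compact, it is
diffeomorphic to $\widetilde L_k$, and $L_{t_k}$ lies in a ball about $x_0$
whose radius tends to zero. By comparison with spheres, $L_t$ shrinks to $x_0$.

Suppose that $N$ is not compact. It is Lagrangian, and it is orientable because
its compact pieces embed in a torus. Positive reach implies that $\sigma$ is
bounded, so Lemma \ref{ends} applies. By Corollary \ref{embedded} it is enough
to prove that $\chi(N)\ge0$.

The link of each conical end is embedded. Indeed, if
$\xi(\vartheta_1,0)=\xi(\vartheta_2,0)$ with $\vartheta_1\ne\vartheta_2$, then
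the points $(\vartheta_1,y)$ and $(\vartheta_2,y)$ of $N$ are at distance
$O(\sqrt y)$ in $\C^2$. Their intrinsic distance tends to infinity as $y\to0$,
and this is incompatible with positive reach.

Take a large ball $B$ about the origin, and then $k$ large. The surface
$\widetilde L_k\cap B$ is a small graph over $N\cap B$, so
\[
\chi(N)=-\chi(\widetilde L_k\setminus{\rm int}\,B).
\]
Every component of $\widetilde L_k\setminus{\rm int}\,B$ has boundary. Thus it
suffices to show that none of them is a disc.

Suppose that a component $\Sigma$ is a disc, and let $E$ be the end of $N$
corresponding to $\partial\Sigma$. The period of $d\beta$ on $\partial\Sigma$
is zero, so $E$ is not cylindrical. Hence $E$ is conical, and its link is a
Legendrian knot $K$. After scaling $\partial B$ to $\s^3$, the curve
$\partial\Sigma$ is $C^1$-close to $K$, and the conormal of $\Sigma$ is close
to the radial direction.

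We compute the Thurston-Bennequin number of $K$, as is done for Lagrangian
fillings in \cite{Ch10}. Extend the inward conormal to a vector field $V$ on
$\Sigma$ with nondegenerate zeros, and let $\Sigma'$ be the push-off of
$\Sigma$ in the normal direction $JV$. The orientation of
$T\Sigma\oplus JT\Sigma$ is opposite to that of $\C^2$, so
$\Sigma\cdot\Sigma'=-\chi(\Sigma)=-1$. Along $\partial\Sigma$ the field $JV$ is
close to the Reeb field. So we may assume that
$\partial\Sigma'\subset\partial B$, and its linking number with
$\partial\Sigma$ is $\tb(K)$. Closing $\Sigma$ and $\Sigma'$ with surfaces
inside $B$, we get two closed surfaces in $\R^4$ with intersection number
$\tb(K)-1$. Hence $\tb(K)=1$.

On the other hand, the inversion of $\Sigma$ in $\partial B$ is a smooth
embedded disc in $B$, so $K$ has slice genus $g_4(K)=0$. Rudolph's inequality
$\tb(K)\le2g_4(K)-1$ \cite{Ru95} gives $\tb(K)\le-1$, a contradiction. \qed

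\vspace{0.3cm}

{\em Proof of Theorem \ref{clifford}.}

Let $\alpha_t$ be the restriction of the Liouville form $\langle Jx,dx\rangle$
to $L_t$. Since the velocity of the flow is $J\nabla\beta$,
\begin{equation}\label{class}
[\alpha_t]=[\alpha_0]-2t\,[d\beta]\quad\text{in }H^1(L_0;\R).
\end{equation}
If $N$ is a torus, then $[\alpha_{t_k}]\to0$, so $[\alpha_0]=2T[d\beta]$ and
$L_0$ is monotone. With Theorem \ref{flow}, this proves the first assertion.

Now let $L_0$ be Hamiltonian isotopic to $\s^1(r)\times\s^1(r)$, so that
$[\alpha_0]=r^2[d\beta]$ and $[d\beta]\ne0$. If $N$ is a torus, the previous
paragraph gives $T=r^2/2$. It remains to exclude $N=\s^1\times\R$.

In that case let $c_k\subset L_{t_k}$ correspond to $\s^1\times\{0\}$. Then
$\oint_{c_k}d\beta=2\pi$ and $\oint_{c_k}\alpha_{t_k}\to0$, so (\ref{class})
again gives $T=r^2/2$. Consequently the embedded tori
$\widetilde L_t=(L_t-x_0)/\sqrt{2(T-t)}$ have constant Liouville class. They
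are therefore all Hamiltonian isotopic to $\s^1\times\s^1$.

Through each point of $\s^1\times\s^1$ pass two holomorphic discs of Maslov
index $2$ and area $\pi$, whose boundaries generate the first homology group.
Since $\pi$ is the least positive symplectic area of a disc, there is no
bubbling. So the mod $2$ count of discs through a point, in each of these two
classes and for a generic tame almost complex structure, is invariant under
Hamiltonian isotopy \cite{EP97}. By Gromov compactness, $\widetilde L_{t_k}$
bounds holomorphic discs of area $\pi$, for the standard complex structure, in
both classes.

The class of $c_k$ is not zero, so the boundary of one of these discs has
nonzero intersection number with it. Fix an integer $\ell$. For large $k$, this
boundary meets each of the circles of $\widetilde L_{t_k}$ corresponding to
$\s^1\times\{j\}$, $j=1,\dots,\ell$. The balls of radius $1/4$ about the
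meeting points are disjoint, and in each of them $\widetilde L_{t_k}$ is a
small graph over the cylinder. By the monotonicity lemma for holomorphic curves
with Lagrangian boundary \cite[Proposition 4.7.2]{Si94}, the disc has area at
least $\varepsilon$ in each ball, where $\varepsilon>0$ does not depend on $k$
or $\ell$. Thus $\pi\ge\ell\varepsilon$ for every $\ell$, which is
absurd. \qed

\end{document}
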